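\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\cnx}{div}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\na{\nabla}
\def\p{\partial}
\def\les{\lesssim}
\def\jr{\llbracket\rho\rrbracket}
\def\jm{\llbracket\mu\rrbracket}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\sA{\mathsf A}
\def\sE{\mathsf E}
\def\bs{\mathbf s}
\numberwithin{equation}{section}

\title{The Muskat problem in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Muskat problem with an interface of any dimension $d$, with or without Lipschitz rigid boundaries, in the scaling invariant space $H^{1+d/2}(\R^d)$. For one fluid we prove local well-posedness for all data in this space, although their slope may be unbounded. In infinite depth the solutions are global. For two fluids we prove local well-posedness under the Rayleigh--Taylor condition, provided that the initial slope and the initial velocity near the interface are bounded. The bound on the velocity cannot be dropped when $d\ge2$ and the viscosities differ: uniformly stable data which are arbitrarily small in $H^{1+d/2}\cap W^{1,\infty}$ can lose the Rayleigh--Taylor condition in arbitrarily short time. The main new tool is a maximum principle for a Zygmund norm of order $d+2$ which is uniform in the slope.
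\end{abstract}
\keywords{Muskat, Hele-Shaw, critical regularity, Rayleigh--Taylor condition}
\maketitle

\section{Introduction}

\subsection{The Muskat problem}
Two fluids with densities $\rho^\pm$ and viscosities $\mu^\pm$ move through a porous medium. They are separated by a graph $\Sigma=\{y=\eta(t,x)\}$, $x\in\R^d$, and fill the regions
\[
\Omega^-=\{b^-(x)<y<\eta(t,x)\},\qquad \Omega^+=\{\eta(t,x)<y<b^+(x)\}.
\]
Each rigid boundary $\Gamma^\pm=\{y=b^\pm(x)\}$ is either absent ($b^\pm=\pm\infty$) or satisfies $\na b^\pm\in L^\infty$. With $N=(-\na\eta,1)$, the equations are
\begin{equation}\label{muskat}
\begin{aligned}
&\mu^\pm u^\pm+\na p^\pm=-\rho^\pm e_y,\quad \cnx u^\pm=0&&\text{in }\Omega^\pm,\\
&p^+=p^-,\quad \p_t\eta=u^\pm\cdot N&&\text{on }\Sigma.
\end{aligned}
\end{equation}
The velocity is square integrable and tangent to $\Gamma^\pm$. We assume $\jr:=\rho^--\rho^+>0$ and set $\jm=\mu^--\mu^+$. In the two-phase problem $\mu^\pm>0$. In the one-phase problem there is no upper fluid: $\mu^+=\rho^+=p^+=0$.

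\subsection{Presentation of the main results}
The scaling $\eta\mapsto\lambda^{-1}\eta(\lambda t,\lambda x)$ singles out the Sobolev exponent
\[
s_c=1+\frac d2 .
\]
Nguyen and Pausader \cite{NP} proved that both problems are locally well posed in $H^s(\R^d)$ for every $s>s_c$, assuming the Rayleigh--Taylor condition in the case of two fluids. They left open the endpoint $s=s_c$. We show that the answer there depends on the number of fluids.

\begin{theo}[Informal version]\label{informal}
Let $d\ge1$, and let the interface stay away from the rigid boundaries.

$(i)$ The one-phase problem is locally well posed in $H^{s_c}(\R^d)$, with no further assumption on the data. In infinite depth it is globally well posed.

$(ii)$ The two-phase problem is locally well posed in $H^{s_c}(\R^d)$ for data which satisfy the Rayleigh--Taylor condition and have bounded slope and bounded velocity near the interface.

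$(iii)$ If $d\ge2$ and $\mu^+\ne\mu^-$, then $(ii)$ fails in infinite depth without the bound on the velocity, even for data that are small in $H^{s_c}\cap W^{1,\infty}$.
\end{theo}

The precise statements are Theorems \ref{th1}, \ref{th2} and \ref{th3}. Two questions remain open.
\begin{itemize}
\item We do not decide whether the extra bounds in $(ii)$ are needed when $d=1$ and $\mu^+\ne\mu^-$, or whether the bound on the slope is needed when $d\ge2$.
\item Part $(iii)$ rules out a locally uniform time of existence. It does not exhibit a single datum for which no solution exists.
\end{itemize}

\subsection{Prior results}
For the subcritical theory we refer to \cite{CGS,Mat,AMS,NP,MP}. Most critical results concern two fluids of equal viscosity in infinite depth, where the equation is explicit. After the small data results of \cite{CL,GL}, Alazard and Q.-H. Nguyen treated large data in $H^{3/2}(\R)$ \cite{AN1} and in $\dot H^2\cap W^{1,\infty}(\R^2)$ \cite{AN2}. Data in $\dot C^1\cap L^2$ were treated in \cite{CNX}. These works need no bound on the velocity.

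With a viscosity jump, small data are covered in the Wiener space \cite{GGPS} and in $\dot B^1_{\infty,1}$ \cite{Ng}. The closest large data result is due to Abels, Matioc and Walker \cite{AMW}. They prove well-posedness in $B^{1+1/p}_{p,1}(\R)$, $1<p<\infty$, for two fluids, $d=1$ and no rigid boundaries. These spaces embed in $C^1$, and none of them contains $H^{3/2}$. Theorem \ref{th2} applies to all their data with $p\le2$ (Remark \ref{besov}), in any dimension and with boundaries. It does not contain their case $p>2$.

For one fluid, global weak or viscosity solutions exist for Lipschitz and rougher data \cite{DGN,STT,AK}. The regularization of sufficiently flat Lipschitz surfaces goes back to Choi, Jerison and Kim \cite{CJK}. In infinite depth, Alazard and Koch \cite{AK} proved that the flow contracts every $L^p$ distance and that $H^s$ solutions are global when $s>s_c$. To our knowledge, neither the persistence of $H^{s_c}$ regularity nor the continuity of the flow in this space was known in any dimension.

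Loss of the Rayleigh--Taylor condition was discovered by Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL}, for overturning interfaces. We borrow their idea of starting near a state where the sign is about to change, but in our examples the slope stays small.

\subsection{Organization of the paper}
Section \ref{sec2} states the results. Section \ref{sec3} proves the maximum principle for one fluid, and Section \ref{sec4} the energy estimates for both problems. The theorems are proved in Section \ref{sec5}. Appendix \ref{appA} records the elliptic and paradifferential results that we quote, and Appendix \ref{appB} contains two summation lemmas.

\section{Reformulation and main results}\label{sec2}

\subsection{Reformulation}
We use the formulation of \cite{NP}. The potentials $\phi^\pm=p^\pm+\rho^\pm y$ are harmonic, satisfy the Neumann condition on $\Gamma^\pm$, and
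\[
\phi^--\phi^+=\jr\eta,\qquad \frac1{\mu^+}N\cdot\na\phi^+=\frac1{\mu^-}N\cdot\na\phi^-\qquad\text{on }\Sigma .
\]
For one fluid $\phi^+=0$ and the second condition is omitted. If $\eta\in H^{1/2}\cap W^{1,\infty}$, there is a unique variational solution, and $\|\na\phi^\pm\|_{L^2}\les\|\eta\|_{H^{1/2}}$ with a constant depending on the slope and on the distance to $\Gamma^\pm$ \cite{NP}. Then \eqref{muskat} becomes
\begin{equation}\label{eq}
\p_t\eta=W(\eta):=-\frac1{\mu^-}N\cdot\na\phi^-|_\Sigma .
\end{equation}
For one fluid we normalize $\rho^-=\mu^-=1$. Then $W(\eta)=-G(\eta)\eta$, where $G(\eta)$ is the Dirichlet--Neumann operator of $\Omega^-$. The Rayleigh--Taylor condition is $\inf\cT>0$, where
\begin{equation}\label{RT}
\cT:=N\cdot\na(p^+-p^-)|_\Sigma=\jr+\jm W=|N|^2a,\qquad a:=\jr-\p_y\phi^-+\p_y\phi^+ .
\end{equation}

The \emph{gap} of $\eta$ is $\inf_{x,\pm}\pm(b^\pm-\eta)$. A \emph{smooth solution} on an interval $I$ is a solution $\eta\in C^1(I;H^\infty)$ with positive gap and $\inf\cT>0$ at each time. For one fluid the last condition is automatic. We set
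\[
Z^s(T)=C([0,T];H^s)\cap L^2(0,T;H^{s+1/2}).
\]
We use \cite[Theorems 2.3 and 2.4]{NP} for large $s$ only: an $H^s$ datum with positive gap and $\inf\cT>0$ has a unique solution in $L^\infty_tH^s\cap L^2_tH^{s+1/2}$, for a time controlled by these three quantities.

\subsection{Main results}

\begin{theo}[One fluid]\label{th1}
Let $d\ge1$ and let $\eta_0\in H^{s_c}(\R^d)$ have positive gap. There exist $T>0$ and a neighborhood $\mathcal U$ of $\eta_0$ in $H^{s_c}$ such that, for each datum in $\mathcal U$, equation \eqref{eq} has a unique solution $\eta\in C([0,T];H^{s_c})$ which is smooth on $(0,T]$. The solution map is continuous from $\mathcal U$ to $C([0,T];H^{s_c})$. If $\Gamma^-=\emptyset$, this holds with $\mathcal U=H^{s_c}$ and every $T>0$.
\end{theo}

For two fluids, let $\cA(K)$ be the set of $\eta$ with gap at least $1/K$ such that
\[
\|\eta\|_{H^{s_c}}+\|\na\eta\|_{L^\infty}\le K,\qquad |u^\pm|\le K\ \text{ where }|y-\eta(x)|<\frac1{2K},\qquad \cT\ge\frac1K .
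\]
Here $\cT=\jr+\jm W$ is understood as a distribution.

\begin{theo}[Two fluids]\label{th2}
Let $d\ge1$ and $\mu^\pm>0$, and let $\mathcal K\subset\cA(K_0)$ be compact in $H^{s_c}$. There exist $T,K>0$ such that, for each datum in $\mathcal K$, equation \eqref{eq} has a solution $\eta\in Z^{s_c}(T)$ which is smooth on $(0,T]$ and takes values in $\cA(K)$. It is unique among solutions having these properties for some $K$. The solution map is continuous from $\mathcal K$ to $Z^{s_c}(T)$.
\end{theo}

\begin{theo}[Breakdown from small data]\label{th3}
Let $d\ge2$, $\Gamma^\pm=\emptyset$, $\mu^\pm>0$ and $\mu^+\ne\mu^-$. For each $\eps>0$ there is $\eta_0\in C^\infty_c(\R^d)$ with
\[
\|\eta_0\|_{H^{s_c}}+\|\na\eta_0\|_{L^\infty}\le\eps,\qquad \cT|_{t=0}\ge\tfrac12\jr,
\]
whose maximal smooth solution has lifespan $T^*\le\eps$ and satisfies $\inf_x\cT(t,x)\to0$ as $t\to T^*$.
\end{theo}

\begin{rema}\label{besov}
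Every $\eta_0\in B^{s_c}_{2,1}(\R^d)$ with positive gap has bounded slope and bounded velocity near $\Sigma$. For such data Theorem \ref{th2} needs only the Rayleigh--Taylor condition, and the solution is continuous in time with values in $B^{s_c}_{2,1}$. This is proved at the end of Subsection \ref{proof2}.
\end{rema}

\subsection{Strategy of proof}
For data in $H^{s_c}$ the slope can be unbounded, so the parabolicity is not uniform. For one fluid we therefore do not perform an energy estimate in $H^{s_c}$. We use instead that $H^{s_c}$ lies halfway between $L^1$ and $B^{d+2}_{\infty,\infty}$. The flow contracts $L^1$ distances. We show that it also decreases the $\dot B^{d+2}_{\infty,\infty}$ seminorm when that seminorm is large, provided the surface is flat at small scales in the sense of Zygmund.

Near a point of slope $M$, the weakest dissipation is $M^2$ times smaller than $\cT$. The main work is to find the same factor in the nonlinear terms. Evaluating a nonlocal operator at a maximum point is in the spirit of \cite{CV,CGSV}. We then interpolate the nonlinear flow, following an idea of Tartar \cite{Tar}, by means of wavelet thresholding as in \cite{CDDD}.

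For two fluids we use the principal symbol found in \cite{NP}, with errors controlled by a quantity that is square integrable in time. We then show that the velocity at time $t$ is close to the initial velocity averaged at scale $t$. This propagates the bounds defining $\cA(K)$.

For Theorem \ref{th3}, we observe that $j$ bumps of slope $1/j$ at separated scales have $H^{s_c}$ norm $O(j^{-1/2})$, yet change the local flow by a fixed factor. In this way we create a strong flow along the interface. In that flow, one more small bump loses the sign condition.

\section{The Dirichlet--Neumann operator: maximum principle and contraction estimates}\label{sec3}

In this section there is one fluid, and we drop the superscript $-$. The pressure $p=\phi-y$ is harmonic, vanishes on $\Sigma$, and is positive in $\Omega$ \cite[proof of Proposition 4.3]{NP}. We have $a=-\p_yp$ and $\cT=1+W$. We write $X=(x,y)$, and $[\cdot]_\beta$ denotes a H\"older seminorm.

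\subsection{Flat surfaces and barriers}
Put $n=d+3$, $\delta_hf=f(\cdot+h)-f$, and
\[
\Lambda(f)=\sup_{h\ne0}|h|^{-d-2}\|\delta_h^nf\|_{L^\infty}\approx\|f\|_{\dot B^{d+2}_{\infty,\infty}} .
\]
We call $f$ \emph{$(\eps,R)$-flat} if $\|\delta^2_hf\|_{L^\infty}\le\eps|h|$ for $|h|\le R$. Since $\dot H^{s_c}\subset\dot B^1_{\infty,\infty}$, for each $\eps$ the elements of a compact subset of $H^{s_c}$ are $(\eps,R)$-flat with a common $R$. Throughout this section $\eps$ is a small constant depending only on $d$.

Let $\eta_r$ be the mollification of $\eta$ at scale $r$ by a smooth radial kernel supported in the unit ball. Suppose that $\eta$ is $(\eps,R)$-flat and $\Lambda(\eta)\le\eps\ell^{-d-1}$, with $\ell\le R$. By Whitney's theorem, $\eta$ is within $C\eps r$ of an affine function on each ball of radius $r\le4R$. Interpolation on balls of radius $\ell$ gives $|\na^2\eta|\les\eps/\ell$. Hence, for $r\le4R$,
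\begin{equation}\label{moll}
\frac{|\eta_r-\eta|}r+|\p_r\eta_r|\les\eps,\qquad |\na_{x,r}^2\eta_r|\les\frac\eps{r+\ell},\qquad |\na\eta_r-\na\eta|\les\eps\log\Big(2+\frac r\ell\Big).
\end{equation}
Whenever $|\p_r\eta_r|\le M/2$, the relation $y=\eta_r(x)-Mr$ defines a regularized depth $r=r(X)$, and
\begin{equation}\label{depth}
\na r=\frac{(\na\eta_r,-1)}{M-\p_r\eta_r},\qquad |\na^2r|\les M^{-1}|\na^2_{x,r}\eta_r|(1+|\na r|)^2 .
\end{equation}

The shape derivative formula \cite{Lan,ABZ} gives $W'(\eta)\zeta=\cL_\eta\zeta$, where
\begin{equation}\label{shape}
\cL_\eta\zeta=-G(\eta)(a\zeta)+\cnx(V\zeta),\qquad V=\na_x\phi|_\Sigma .
\end{equation}
We also apply $\cL_\eta$ to constants, with $G(\eta)1=0$. For $r_0\le1/2$, let $\cC=\cC(K,r_0)$ be the convex set of $(\eps,r_0)$-flat functions with $\|\eta\|_{L^\infty}\le K$ and gap at least $r_0$.

\begin{lemm}\label{barrier}
Let $\eta\in\cC\cap H^\infty$ and $\Lambda(\eta)\le\eps\ell^{-d-1}$, with $\ell\le r_0$. Then on $\Sigma$, with constants depending only on $\cC$ and $\|\na b^-\|_{L^\infty}$,
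\[
|N|\les\log(1/\ell),\qquad \ell^{1/4}\les a\les\ell^{-1/4},\qquad |W|+|\cL_\eta1|\les\ell^{-2/3}.
\]
\end{lemm}

\begin{proof}
The first bound follows from \eqref{moll}. Take $M=1$ in \eqref{depth}. The surface $\{r=r_0/2\}$ is at distance $\gtrsim1$ from $\Sigma$ and from $\Gamma$. We claim that $p\approx1$ on it.

The maximum principle gives $|\phi|\le K$. This yields the upper bound, and also $p\ge1$ for $y\le-K-1$. For test functions vanishing near $\Sigma$ we have $\int_\Omega\na p\cdot\na\varphi=\int_\Gamma\varphi\,dx$. Taking $\varphi=\chi^2/(p+\lambda)$ and letting $\lambda\downarrow0$, we get
\[
\int_\Omega\chi^2|\na\log p|^2+\int_\Gamma\frac{\chi^2}p\,dx\les\int_\Omega|\na\chi|^2 .
\]
Choose a cutoff $\chi$ which vanishes above $\eta_{r_0}-r_0/10$ and equals $1$ on $\{|x-x_0|\le1,\ -K-1\le y\le\eta_{r_0}-r_0/5\}$. Integrate $\p_y\log p$ along vertical segments starting on $\Gamma$ or at height $-K-1$. This bounds the integral of $(\log p)_-$ over the part of that set lying in $\Omega$. Harnack's inequality now proves the claim.

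By \eqref{moll} and \eqref{depth}, $|\Delta r|\le C\eps|\na r|^2/(r+\ell)$. So in $\{0<r<r_0/2\}$ the function $(r+\ell)^\beta-\ell^\beta$ is subharmonic for $\beta=5/4$ and superharmonic for $\beta=3/4$. Comparison with $p$ gives the bounds on $a$, hence on $W=|N|^2a-1$.

Finally, $\cL_\eta1=N\cdot\na w$, where $w$ is the variational harmonic extension of $\phi_y|_\Sigma$ minus $\phi_y$. This function vanishes on $\Sigma$ and is $O(\ell^{-1/4})$ on $\{r=r_0/2\}$. The upper barrier gives $|\cL_\eta1|=|N|^2|w_y|\les|N|^2\ell^{-1/2}$.
\end{proof}

\subsection{A pointwise inequality uniform in the slope}

\begin{theo}\label{key}
There exist $\nu,c>0$ depending only on $d$ such that the following holds if $\eps$ is small. Let $\eta\in C^\infty_b(\R^d)$ with $\eta(0)=0$, and put $M=|N(0)|$ and $R=(M/\eps)^\nu$. Assume that $\eta$ is $(\eps,R)$-flat and $\Lambda(\eta)=\eps$. Let $p$ be positive and harmonic in $\{y<\eta\}\cap B_R$ and vanish on $\Sigma\cap B_R$. Put $a=-p_y$ and $\cT=|N|^2a|_\Sigma$. Then, for $0<|h|\le2$,
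\[
\pm\delta^n_h\eta(0)=\eps|h|^{d+2}\quad\Longrightarrow\quad\pm\delta^n_h\cT(0)\le-c\,\eps\,a(0)|h|^{d+1}.
\]
\end{theo}

\begin{proof}
All constants in this proof depend only on $d$. Put $m=\na\eta(0)$, $e=N(0)/M$ and $\theta=\eps M^{-1}\log^2R$. The exponent $\nu$ is fixed in Step 6. Then $\theta\to0$ as $\eps\to0$, uniformly in $M$.

{\bf Step 1. A model domain.} Let $f=\chi(x/R)(\eta-m\cdot x)$, where $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. By \eqref{moll} with $\ell=1$,
\begin{equation}\label{fb}
\|\na f\|_{L^\infty}\les\eps\log R,\qquad [\na f]_{1/4}+\|\na^2f\|_{C^{d-1/4}}+\Lambda(f)\les\eps .
\end{equation}
Denote the given objects by $\eta^\circ,p^\circ,\cT^\circ$. From now on $\eta=m\cdot x+f$ and $\Omega=\{y<\eta\}$. The boundary is $\Sigma=\{X\cdot e=f(x)/M\}$. It is a graph over $e^\perp$ with slope $O(\theta)$, uniformly of class $C^{d+7/4}$. Let $\sigma$ be the distance to $\Sigma$.

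With this $M$, \eqref{depth} gives $\na r=-e+O(\theta)$ and
\[
|\Delta r|\le\omega(r):=C\eps M^{-1}\log R\,\min(1,r^{-1},Rr^{-2}),\qquad \int_0^\infty\omega\les\theta .
\]
Let $\psi''=-4\omega$ and $\psi(0)=\psi'(\infty)=0$. Then $M(r-\psi(r))$ is subharmonic and $M(r+\psi(r))$ is superharmonic. Let $p$ be a harmonic function between them, and define $a$ and $\cT$ from this $p$.

On $\Sigma$, both $|\na p|$ and $|N|$ equal $M(1+O(\theta))$, and $a=|\na p|/|N|$. The harmonic function $\na p$ is bounded, so the maximum principle and Schauder estimates give, in $\Omega$,
\begin{equation}\label{base}
\na p=-M(e+O(\theta)),\quad a=1+O(\theta),\quad \|\na p\|_{C^{d+1/2}}\les M,\quad\|a\|_{C^{3/2}}\les1 .
\end{equation}
In particular $p\approx M\sigma$, and $|\na^ka|\les\theta\sigma^{-k}$ for $k\ge1$.

{\bf Step 2. The linear problem.} Let $Lu=a^{-1}\Delta(au)=\Delta u+2\na\log a\cdot\na u$. Define
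\[
|S|_\beta=\sup_{X\in\Omega}\sigma^{-\beta}\big(\|S\|_{L^\infty(B)}+\sigma^{1/2}[S]_{1/2;B}\big),\qquad\sigma=\sigma(X),\quad B=B(X,\sigma/2),
\]
so that $|S_1S_2|_{\beta_1+\beta_2}\le|S_1|_{\beta_1}|S_2|_{\beta_2}$. For $\beta\in\{1/4,1/2\}$, the problem $Lu=S$, $u|_\Sigma=\zeta$ has a unique solution of sublinear growth, and
\begin{align}
|\na u|_{\beta-1}+|\na^2u|_{\beta-2}&\les I_\beta:=[\zeta]_{\beta;\Sigma}+|S|_{\beta-2},\label{L1}\\
\|\na u\|_{C^{1/4}}+|\na u|_0+|\na^2u|_{-3/4}&\les I_\beta+\|\na_\Sigma\zeta\|_{C^{1/4}(\Sigma)}+|S|_{-3/4}.\label{L2}
\end{align}
Indeed, a Whitney extension reduces \eqref{L1} to $\zeta=0$. By \eqref{base}, $L(p/M)^\beta\le-c\sigma^{\beta-2}$. This barrier gives a solution with $|u|\les I_\beta\sigma^\beta$, and interior Schauder estimates give \eqref{L1}. Uniqueness is the Phragm\'en--Lindel\"of theorem for $au$, since $\Omega$ lies in a half-space. Estimate \eqref{L2} follows from \eqref{L1} where $\sigma\gtrsim1$. Near $\Sigma$ it is \eqref{GH}, applied on unit balls to $a(u-\mathrm{const})$.

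For $\zeta=\zeta(x)$ and $F=F(X)$, both modulo constants, set
\begin{align*}
\|\zeta\|&=[\zeta]_{1/4}+[\na\zeta]_{1/4},\\
\|F\|&=|\na F|_0+|\na F|_{-3/4}+|\na^2F|_{-3/4}+|\na^2F|_{-7/4}+M|\na F_y|_{-3/4}.
\end{align*}
The projection $X\mapsto x$ decreases distances, so $\|\zeta\|$ controls the boundary norms in \eqref{L1} and \eqref{L2} with $\beta=1/4$. Let $\cH\zeta$ be the solution with $S=0$, and $\cS S$ the solution with $\zeta=0$. We claim that
\begin{equation}\label{gain}
\|\cH\zeta\|\les\|\zeta\| .
\end{equation}

Only the term carrying the factor $M$ needs proof. The function $Y_i=\p_ip/a$ equals $\cH\p_i\eta$, so $|\na Y_i|\les1$ by \eqref{fb} and \eqref{L2}. Differentiating $aY_i=\p_ip$ in $y$ gives $a_yY_i=-\p_ia-a\p_yY_i$. Hence $|a_y|(1+|\na\eta|)\les1$ on $\Sigma$. Since $a_y$ is bounded and harmonic, $|a_y|\les1/M$ in $\Omega$. Therefore $\mathsf b=a_y/a$ satisfies
\begin{equation}\label{bb}
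|\mathsf b|_0+|\na\mathsf b|_{-1}\les M^{-1},\qquad|\mathsf b|_{-1}\les1 .
\end{equation}
Any function $u$ with trace $\zeta$ satisfies
\begin{equation}\label{trace}
\na u=(\na\zeta,0)+u_yN,\qquad |N|^2u_y=N\cdot\na u+\na\eta\cdot\na\zeta\qquad\text{on }\Sigma .
\end{equation}
For $u=\cH\zeta$ this gives $[u_y]_{1/4;\Sigma}\les\|\zeta\|/M$. Also $Lu_y=-2\na\mathsf b\cdot\na u$, so $|Lu_y|_{-7/4}\les\|\zeta\|/M$. Applying \eqref{L1} to $u_y$ proves \eqref{gain}.

{\bf Step 3. The nonlinear problem.} We look for a harmonic function $P$ below the graph of $\eta+\zeta$ in the form
\[
P(x,y+F(x,y))=p(x,y),\qquad F|_\Sigma=\zeta .
\]
At the displaced point, $\na P$ equals $\mathsf V=\na p+a\na F/(1+F_y)$. Thus $P$ is harmonic if and only if $\cnx((1+F_y)\mathsf V)=\p_y(\mathsf V\cdot\na F)$. Since $\Delta p=\Delta a=0$, this reads
\begin{equation}\label{NL}
LF=\cN(F):=\mathsf bQ+\p_yQ,\qquad Q=\frac{\na F\cdot\na F}{1+F_y}.
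\end{equation}
Every term of $\p_yQ$ contains one factor $\na F$ and one factor $\na F_y$. By \eqref{bb}, for small complex-valued $F$,
\[
|\cN(F)|_{-7/4}+M|\cN(F)|_{-3/2}+M|\cN(F)|_{-3/4}\les\|F\|^2 .
\]
Using \eqref{L1} with $\beta=1/4$ and \eqref{L2} with $\beta=1/2$, we obtain
\[
\|\cS\cN(F)\|+M\|\na\cS\cN(F)\|_{L^\infty}\les\|F\|^2 .
\]
The map $\cN$ is holomorphic. So, by contraction, $F=\cH\zeta+\cS\cN(F)$ has a solution which is holomorphic in $\zeta$ on a ball $\|\zeta\|<c$, with $\|F\|\les\|\zeta\|$.

For real $\zeta$, the Rayleigh--Taylor function of $P$ is $\cT_\zeta=a|N-(\na\zeta,0)|^2/(1+F_y)$. By \eqref{trace} it equals $\cT+a(\na\eta\cdot\na\zeta-N\cdot\na F+Q)$. Consequently
\begin{equation}\label{expand}
\cT_\zeta(0)=\cT(0)+\big[a(m\cdot\na\zeta-N\cdot\na\cH\zeta)\big](0)+\cR(\zeta),\qquad|\cR(\zeta)|\les\|\zeta\|^2,
\end{equation}
where $\cR=[a(Q-N\cdot\na\cS\cN(F))](0)$ is holomorphic on the same ball.

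{\bf Step 4. Translations.} Take $\zeta_\tau=\eta(\cdot+\tau)-\eta$ with $|\tau|\le2n$. Then $\|\zeta_\tau\|\les\eps|\tau|$. The function $P-p(\cdot+(\tau,0))$ is harmonic, has sublinear growth and vanishes on the boundary, so it is zero. Thus $\cT_{\zeta_\tau}(0)=\cT(\tau)$. By \eqref{fb} and Taylor's formula,
\[
\Big\|\zeta_\tau-\sum_{1\le|\alpha|\le d}\frac{\tau^\alpha}{\alpha!}\p^\alpha\eta\Big\|\les\eps|\tau|^{d+1/2},\qquad\|\p^\alpha\eta\|\les\eps\quad(1\le|\alpha|\le d).
\]
Cauchy's estimates give $\|\cR'(\zeta)\|\les\|\zeta\|$ and bound the higher derivatives of $\cR$. Hence $\cR(\zeta_\tau)$ is a polynomial in $\tau$ of degree at most $d+1$, plus $O(\eps^2|\tau|^{d+3/2})$. With $g=\delta_h^n\eta$, \eqref{expand} yields
\begin{equation}\label{diffT}
\delta^n_h\cT(0)=\big[a(m\cdot\na g-N\cdot\na\cH g)\big](0)+O(\eps^2|h|^{d+3/2}).
\end{equation}

{\bf Step 5. The sign of the linear term.} By linearity we may suppose $g(0)=g_0:=\eps|h|^{d+2}$. We have $|g|\le g_0$ on $B_{R/2}$, where $g=\delta_h^n\eta^\circ$, and $|g|\les g_0$ everywhere. In particular $\na g(0)=0$.

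Let $r=C_1M|h|$, with $C_1$ a large constant, and let $m'=\na\eta_r(0)$. By \eqref{moll}, $|m'-m|\ll M$, and the part of $\Sigma$ above the ellipsoid $\{|x|^2+(m'\cdot x)^2\le r^2\}$ lies in $B_{Cr}$. Let $\varphi$ be a smooth probability density adapted to this ellipsoid. Then $\varphi\les Mr^{-d}$ and $\|\delta^n_{-h}\varphi\|_{L^1}\les C_1^{-n}$.

Split $f=f_{\rm lo}+f_{\rm hi}$ at frequency $(C_1|h|)^{-1}$. The bound on $\Lambda(f)$ gives $|\delta_h^nf_{\rm lo}|\les g_0/C_1$ and $|f_{\rm hi}|\les C_1^{d+2}g_0$. It follows that $|\int\varphi g|\les g_0/C_1$. Fix $C_1$ so that this integral is at most $g_0/4$. Then $\{g\le g_0/2\}$ has $\varphi$-measure at least $1/6$. Since $dS\approx M\,dx$, we have $g\le g_0/2$ on a subset of $\Sigma\cap B_{Cr}$ of area $\gtrsim r^d$.

The boundary Harnack principle compares the Green function with $p\approx M\sigma$. It shows that the Poisson kernel of $\Omega$ is comparable to $\sigma(X)|X-Y|^{-d-1}$. The function $v=a(g_0-\cH g)$ is bounded and harmonic, and $v(0)=0$. Evaluate it at $-te$, divide by $t$ and let $t\downarrow0$. This gives
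\[
-e\cdot\na v(0)\ge c\int_\Sigma\frac{v_+\,dS}{|Y|^{d+1}}-C\int_\Sigma\frac{v_-\,dS}{|Y|^{d+1}}\ge c\frac{g_0}r-C\frac{g_0}R\gtrsim\frac{g_0}{M|h|}.
\]
Hence $[aN\cdot\na\cH g](0)\gtrsim g_0/|h|$. By \eqref{diffT}, the theorem holds for the model.

{\bf Step 6. Return to $p^\circ$.} The two domains coincide in $B_R$. Normalize $p^\circ$ so that $p^\circ/p=1$ at the origin. By the boundary Harnack principle, $|p^\circ/p-1|\les(|X|/R)^\gamma$ in $B_{R/2}$, for some $\gamma=\gamma(d)\in(0,1]$. Apply \eqref{DS} to $p^\circ-p$ on unit balls centered on $\Sigma\cap B_{CM}$.

Each $x$-derivative of a function restricted to $\Sigma$ costs at most a factor $CM$. So on $\{|x|\le2n\}$ the function $\varpi=\cT^\circ/\cT-1$ satisfies
\[
\|\varpi\|_{C^{d+3/2}}\les M^{d+2}(M/R)^\gamma,\qquad\text{while}\qquad\|\cT\|_{C^{d+1/2}}\les M^{d+3}.
\]
Since $\varpi(0)=0$, the product $\varpi\cT=\cT^\circ-\cT$ is a polynomial of degree at most $d+1$, plus $O(M^{2d+6}R^{-\gamma}|x|^{d+3/2})$. With $\nu=(2d+6)/\gamma$ we have $M^{2d+6}R^{-\gamma}\le\eps^2$. Thus \eqref{diffT} also holds for $\cT^\circ$, which finishes the proof.
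\end{proof}

\subsection{Monotonicity and contraction}

\begin{prop}\label{mono}
There is $\ell_0\in(0,r_0]$, depending only on $\cC$ and $\|\na b^-\|_{L^\infty}$, such that the following holds for smooth solutions on $(0,T]$, $T\le1$, with values in $\cC$.

$(i)$ The length $\ell(t)=\min\{\ell_0,(\eps/\Lambda(\eta(t)))^{1/(d+1)}\}$ is nondecreasing. Moreover $\ell(t)\gtrsim t^{4/3}$ and $|\p_t\eta|\les t^{-8/9}$.

$(ii)$ If $\zeta$ is the difference of two such solutions and $0<t_0<t$, then
\[
\|\zeta(t)\|_{L^1}\le\|\zeta(t_0)\|_{L^1},\qquad\|\zeta(t)\|_{L^2}\les\|\zeta(t_0)\|_{L^2}.
\]
\end{prop}

\begin{proof}
$(i)$ The function $\Lambda(t)=\Lambda(\eta(t))$ is locally Lipschitz. The supremum defining it is attained at some $(x,h)$, and for almost every $t$ we have $\Lambda'=\pm|h|^{-d-2}\delta_h^n\cT(x)$, with the sign of $\delta_h^n\eta(x)$.

Suppose $\ell<\ell_0$. If $\ell_0$ is small, the bound $|\eta|\le K$ forces $|h|\le r_0$. Flatness then gives $\Lambda|h|^{d+2}\le2^{d+1}\eps|h|$, that is, $|h|\le2\ell$. Since $|N|\les\log(1/\ell)$, the radius $\ell(|N|/\eps)^\nu$ is smaller than $r_0$ and than the distance to $\Gamma$. We may therefore apply Theorem \ref{key} after a translation and a dilation by $1/\ell$. Together with Lemma \ref{barrier}, it gives $\Lambda'\le-c\ell^{1/4}\Lambda/\ell$, or $\ell'\ge c\ell^{1/4}$. The bound on $\p_t\eta$ follows from Lemma \ref{barrier}.

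$(ii)$ We have $\p_t\zeta=\int_0^1\cL_{\eta^\theta}\zeta\,d\theta$, where $\eta^\theta\in\cC$ is the segment joining the two solutions. By $(i)$ and Lemma \ref{barrier}, $|\cL_{\eta^\theta}1|\le Ct^{-8/9}$. Let $I(t)=\int_{t_0}^tCs^{-8/9}ds$ and $w=\zeta-\lambda e^{I}$, with $\lambda>0$. Then $\p_tw\le\int_0^1\cL_{\eta^\theta}w\,d\theta$, and $w_+$ has compact support.

If $\Phi$ is a nondecreasing Lipschitz function vanishing on $(-\infty,0]$, and $\tilde w$ is the harmonic extension of $aw$, then
\[
\int\Phi(aw)\,G(\eta^\theta)(aw)\,dx=\int_\Omega\Phi'(\tilde w)|\na\tilde w|^2\ge0 .
\]
Since $a>0$, letting $\Phi\to1_{(0,\infty)}$ gives $\int_{\{w>0\}}G(\eta^\theta)(aw)\ge0$. Also $\int_{\{w>0\}}\cnx(Vw)=0$. By \eqref{shape},
\[
\int(\zeta(t)-\lambda e^{I(t)})_+\,dx\le\int(\zeta(t_0)-\lambda)_+\,dx .
\]
The same holds for $-\zeta$. Letting $\lambda\to0$ gives the $L^1$ bound, and integrating in $\lambda$ gives the $L^2$ bound.
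\end{proof}

In infinite depth, part $(ii)$ is due to Alazard and Koch \cite{AK}.

\section{Paralinearization and energy estimates}\label{sec4}

Subsections \ref{flat} and \ref{energy} apply to both problems. For one fluid, all terms from the upper side are omitted. We write $E_s=E_s(\eta)=(1+\|\eta\|_{L^2}^2+\|\eta\|_{\dot H^s}^2)^{1/2}$.

\subsection{Straightening the interface}\label{flat}
Suppose that $\|\eta\|_{L^2}+\|\na\eta\|_{L^\infty}\le K$ and that the gap is at least $4r_0$, with $r_0\le1$. Constants may depend on $K$, $r_0$, $\|\na b^\pm\|_{L^\infty}$, $\mu^\pm$ and an upper bound for $\jr$. Let $\eta_*$ be a mollification of $\eta$, at a scale depending on $K$ and $r_0$, with $|\eta-\eta_*|\le r_0/100$. When we compare two surfaces at distance at most $r_0/100$, we use the same $\eta_*$ for both. Put
\[
\varrho(x,z)=z+\eta_*(x)+\sE(\eta-\eta_*),\qquad \sE g=\chi(z/r_0)e^{\alpha^2z^2\Delta}g,
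\]
where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$ and $|\chi'|\le4$. For small $\alpha=\alpha(K)$ we have $\varrho_z\ge1/2$. The operator $\sE$ gains half a derivative in Sobolev spaces.

Let $v^\pm=\phi^\pm(x,\varrho)$ and $U=(\na\varrho-e_z,\na v)$. Unless stated otherwise, norms of $U$ are taken on the two strips $S^\pm=\{0<\pm z<2r_0\}$ separately. The elliptic problem becomes
\begin{equation}\label{weak}
\pm\mu^\pm\int W\varphi|_{z=0}\,dx=\int_{\pm z>0}J(U)\cdot\na\varphi,\qquad (v^--v^+)|_{z=0}=\jr\eta,
\end{equation}
for all test functions $\varphi$, where
\[
J(U)=A\na v,\qquad A=\begin{pmatrix}\varrho_zI&-\na_x\varrho\\-\na_x\varrho^T&(1+|\na_x\varrho|^2)/\varrho_z\end{pmatrix}.
\]
Let $B=v_z/\varrho_z$ and $V=\na_xv-B\na_x\varrho$, so that $J=(\varrho_zV,B-V\cdot\na_x\varrho)$. For $\dot U=(\na\dot\varrho,\na\dot v)$ we find
\begin{equation}\label{lin}
J'(U)\dot U=A(\na\dot v-B\na\dot\varrho)+\mathsf S\na\dot\varrho,\qquad\mathsf S=\begin{pmatrix}0&V\\-V^T&0\end{pmatrix}.
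\end{equation}

\begin{lemm}\label{tame}
If $\|U\|_{L^\infty}\le K$, then $\|U\|_{H^k}\les E_{k+1/2}$ for every integer $k\ge0$. For two surfaces, $\|U_1-U_2\|_{L^2}\les(1+\|U_2\|_{L^\infty})\|\eta_1-\eta_2\|_{H^{1/2}}$, with the $L^2$ norm taken over the whole domain.
\end{lemm}

\begin{proof}
The function $\tilde v=v-1_{z<0}\jr\sE\eta$ has no jump at $z=0$; for one fluid it vanishes there. So the boundary terms cancel when we divide \eqref{weak} by $\mu^\pm$, test with $\tilde v$ or its $x$-derivatives, and add. Testing the difference of two equations with $\tilde v_1-\tilde v_2$ gives the second assertion, since $A_1=A_2$ for $|z|\ge r_0$.

The case $k=0$ is the variational bound. On $\{3r_0/2\le|z|\le5r_0/2\}$, interior estimates bound every $H^k$ norm of $\na v$ by $C\|\eta\|_{H^{1/2}}$. For $1\le i\le k$, the Gagliardo--Nirenberg inequality gives
\[
\|\na^iA\,\na^{k-i}\na v\|_{L^2}\les E_{k+1/2}^{i/k}\|U\|_{H^k}^{1-i/k}=:\Theta_i .
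\]
Apply $\p_x^k$ to \eqref{weak} and test with $\p_x^k\tilde v$ times a cutoff in $z$. This gives $\|\p_x^k\na v\|_{L^2}\les E_{k+1/2}+\sum\Theta_i$. The equation $\cnx(A\na v)=0$ gives the same bound for the other derivatives, by induction on the number of $z$-derivatives. Young's inequality concludes the proof.
\end{proof}

\subsection{Energy estimates}\label{energy}

\begin{lemm}\label{garding}
Let $(\gamma,\gamma')$ be $(\frac12,\frac14)$ or $(\frac34,\frac12)$. Suppose that $\underline a:=\inf_\Sigma a\ge0$, and that $\varrho_z\ge1/2$ and $\|U\|_{L^\infty}+\ell^\gamma[U]_\gamma\le K$ on $\{0<\pm z<\ell\}$. Suppose that, for $\varphi$ supported in $\{|z|<\ell\}$,
\[
\pm\mu^\pm\int\dot W\varphi|_{z=0}\,dx=\int_{\pm z>0}\big(J'(U)\dot U+R\big)\cdot\na\varphi,
\]
and that $\dot\varrho=\zeta$ and $\dot v^--\dot v^+=\jr\zeta$ at $z=0$. Put $\cN_0=\ell^{-1/2}\|\zeta\|_{L^2}$ and $\cN=\|\dot U\|_{L^2}+\|\zeta\|_{\dot H^{1/2}}+\cN_0$. Then, with constants independent of $\underline a$ and $\ell$,
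\[
(\mu^++\mu^-)\int\dot W\zeta+c\,\underline a\|\zeta\|^2_{\dot H^{1/2}}\le C\cN\big(\|R\|_{L^2}+\cN^{1-2\gamma'}\cN_0^{2\gamma'}\big).
\]
\end{lemm}

\begin{proof}
By scaling we may take $\ell=1$. A subscript $0$ denotes the trace at $z=0$; the matrix $A_0$ is the same on both sides. Let $\Xi^\pm=(i\xi,\omega^\pm(x,\xi))$ solve $\Xi\cdot A_0\Xi=0$ with $\mp\operatorname{Re}\omega^\pm\ge c|\xi|$. Then
\[
e_z\cdot A_0\Xi^\pm=\mp\lambda,\qquad\lambda=\sqrt{|N|^2|\xi|^2-(\na\eta\cdot\xi)^2}.
\]
We use the real test functions
\[
\varphi^\pm=\chi(z)\big(T_{\exp(z\omega^\pm)}\zeta+(1-T_1)\zeta\big),
\]
both of which have trace $\zeta$.

On $|\xi|\sim2^j$, the $\Gamma^0_\gamma$ seminorms of $\exp(z\omega^\pm)$ are $O(e^{-c|z|2^j})$. Applying the rules of Appendix \ref{appA} on each dyadic block, we thus gain half a derivative in $L^2_z$. Write $\simeq$ for equality up to a term bounded in $L^2_{x,z}$ by $C\|\zeta\|_{H^{1/2-\gamma'}}$. Then $\|\na\varphi\|_{L^2}\les\|\zeta\|_{H^{1/2}}$ and $\na\varphi\simeq\chi T_{\Xi\exp(z\omega)}\zeta$.

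Let $\mathsf M$ be $A$ or $\mathsf S^T-BA$. We replace $\mathsf M$ by $\mathsf M_0$, with error $O(|z|^\gamma)$, and then by $T_{\mathsf M_0}$. This gives
\[
\mathsf M\na\varphi\simeq\chi T_{\mathsf j}\zeta,\qquad\mathsf j=\mathsf M_0\Xi\exp(z\omega).
\]
Since $\mathsf S$ is antisymmetric, $\Xi\cdot\mathsf M_0\Xi=0$ in both cases. Hence
\[
\cnx(\chi T_{\mathsf j}\zeta)=\chi T_{\cnx_x\mathsf j}\zeta+\chi'T_{\mathsf j\cdot e_z}\zeta .
\]
This function has spectrum away from the origin, and its $L^2_zH^{-1}$ norm is $O(\|\zeta\|_{H^{1/2-\gamma'}})$. It is therefore the $x$-divergence of a field $\simeq0$. For $w=\dot v$ or $w=\dot\varrho$, integration by parts yields
\[
\int_{\pm z>0}\na w\cdot\mathsf M\na\varphi=\mp\langle T_{e_z\cdot\mathsf M_0\Xi^\pm}\zeta,w_0\rangle+O(\cN\|\zeta\|_{H^{1/2-\gamma'}}).
\]
Insert this into \eqref{lin}, and subtract the lower equation from the upper one. By the jump condition and \eqref{RT},
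\[
(\mu^++\mu^-)\int\dot W\zeta=-\langle T_{a\lambda}\zeta,\zeta\rangle+\langle T_{i(V_0^--V_0^+)\cdot\xi}\zeta,\zeta\rangle+O\big(\cN(\|R\|_{L^2}+\|\zeta\|_{H^{1/2-\gamma'}})\big).
\]
Up to errors of the same size, the second term vanishes by the adjoint rule, and
\[
\langle T_{a\lambda}\zeta,\zeta\rangle=\int a|T_{\sqrt\lambda}\zeta|^2\ge c\,\underline a\|\zeta\|^2_{\dot H^{1/2}}.
\]
It remains to note that $\|\zeta\|_{H^{1/2-\gamma'}}\les\cN^{1-2\gamma'}\cN_0^{2\gamma'}$.
\end{proof}

\begin{prop}\label{apriori}
Let $\eta$ be a smooth solution as in Subsection \ref{flat}, with $\|U\|_{L^\infty}\le K$ and $a\ge1/K$. Put $\cB=1+\|U\|_{C^{1/2}}$. For every integer $k\ge2$,
\begin{equation}\label{Ek}
\frac d{dt}E_k^2+cE^2_{k+1/2}\les\cB^2E_k^2+\cB^4E_{k-1/2}^2 .
\end{equation}
There is $\theta_0>0$ such that, if $\eta'$ is a second solution with $\|U-U'\|_{L^\infty}\le\theta_0$, then $\zeta=\eta-\eta'$ satisfies
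\begin{equation}\label{D}
\frac d{dt}\|\zeta\|^2_{L^2}+c\|\zeta\|^2_{H^{1/2}}\les\cB^2\|\zeta\|^2_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
We apply Lemma \ref{garding} with $\gamma=1/2$ and $\ell=r_0\cB^{-2}$. For \eqref{D}, take $\dot U=U-U'$. Then $|R|\les\theta_0|\dot U|$, and $\|\dot U\|_{L^2}\les\|\zeta\|_{H^{1/2}}$ by Lemma \ref{tame}. Young's inequality gives \eqref{D} if $\theta_0$ is small.

For \eqref{Ek}, take $\zeta=\p_x^k\eta$ and $\dot U=\p_x^kU$. Then $R=\p_x^kJ(U)-J'(U)\p_x^kU$ is a sum of bounded multiples of products $\prod_{i=1}^l\p_x^{k_i}U$, with $l\ge2$, $k_i\ge1$ and $\sum k_i=k$. Let $\beta=\frac1{2(l-1)}$ and $\theta_i=\frac{k_i-\beta}{k-1/2-\beta}$, so that $\sum\theta_i=1$. The Gagliardo--Nirenberg inequality \cite{BM} gives
\[
\|\na^{k_i}U\|_{L^{2/\theta_i}}\les\|U\|_{C^\beta}^{1-\theta_i}\|U\|_{H^{k-1/2}}^{\theta_i},\qquad\|U\|^{l-1}_{C^\beta}\les\cB .
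\]
Hence $\|R\|^2_{L^2}\les\cB^2E_{k+1/2}E_{k-1/2}$ by Lemma \ref{tame}. We sum over all derivatives of order $k$ and use Young's inequality, together with the fact that $\|\eta\|_{L^2}$ is nonincreasing.
\end{proof}

\begin{rema}\label{cont}
The proof of \eqref{Ek} applies to the $H^k$ solutions of \cite{NP}, for large $k$. So $H^\infty$ data with positive gap and $\inf\cT>0$ have smooth solutions. These continue as long as the slope and $\cB$ stay bounded, and the gap and $a$ stay bounded below.
\end{rema}

\subsection{Stability of the velocity}
We now assume $\mu^\pm>0$. Let $q=2(d+1)$ and $Y=H^{1/2}\cap W^{1-1/q,q}(\R^d)$, so that $H^{s_c-1/2}\subset Y\subset C^{1/2}$.

Fix a Lipschitz function $\eta_0\in H^{s_c}$ with positive gap. Since $H^{(d+1)/2}(\R^{d+1})\subset VMO$, the matrix $A$ has small mean oscillation at small scales, uniformly for $\eta$ as in Subsection \ref{flat} and close to $\eta_0$ in $H^{s_c}$. Thus \eqref{DK} applies to $A/\mu^\pm$. For two such surfaces, the second estimate being for smooth $\eta$, we have
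\begin{equation}\label{Lq}
\|U-U'\|_{L^q}\les(1+\|U'\|_{L^\infty})\|\eta-\eta'\|_Y,\qquad\|\na U\|_{L^q}\les(1+\|U\|_{L^\infty})E_{s_c+1/2}.
\end{equation}
Indeed, $w=\tilde v-\tilde v'$ solves $\cnx(\mu^{-1}A\na w)=\cnx F$ with $|F|\les(1+|U'|)|\na\sE(\eta-\eta')|$. We sum \eqref{DK} over a covering by balls and use Lemma \ref{tame}. For the second estimate we argue in the same way with $w=\p_{x_i}\tilde v$. Here $F$ is bounded in $L^2\cap L^q$ because $H^{d/2}(\R^{d+1})\subset L^q$, and $\na w$ is bounded in $L^2$ by Caccioppoli's inequality. The derivative $\p_z^2v$ is recovered from the equation.

For $X\in S^\pm$ and $r\le r_0$, let $\langle f\rangle_{X,r}$ be the mean of $f$ over $B(X,r)\cap S^\pm$. The inequalities of Morrey and H\"older give
\begin{equation}\label{morrey}
[U]_{1/2}\les\|\na U\|_{L^q},\qquad |U(X)-\langle U'\rangle_{X,r}|\les r^{1/2}\|\na U\|_{L^q}+r^{-1/2}\|U-U'\|_{L^q}.
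\end{equation}
The next lemma uses the quantity
\[
\mathrm d_r(\eta)=\|\eta-\eta_0\|_{H^{s_c}}+r^{-1/2}\|\eta-\eta_0\|_Y+r^{1/2}E_{s_c+1/2}(\eta),
\]
which is small when $\eta$ resembles $\eta_0$ smoothed at scale $r$.

\begin{lemm}\label{stable}
Let $\eta_0\in\cA(K_0)$. There are $K$ and $\eps_1>0$ such that each $\eta\in H^\infty$ with $\mathrm d_r(\eta)\le\eps_1$ for some $r$ satisfies
\[
\eta\in\cA(K),\qquad\|U\|_{L^\infty}\le K,\qquad a\ge1/K,\qquad\cB+\|W(\eta)\|_Y\les E_{s_c+1/2}.
\]
Two such surfaces with the same $r$ satisfy $\|U-U'\|_{L^\infty}\le\theta_0$. The constants are uniform for $\eta_0$ in a subset of $\cA(K_0)$ which is compact in $H^{s_c}$.
\end{lemm}

\begin{proof}
Take $r_0=\min(1,1/(8K_0))$, and note that $r\le\eps_1^2$. Mollifying at scale $r$ gives
\[
|\na\eta|\le|\na(\eta_0)_r|+|\na(\eta-\eta_0)_r|+|\na(\eta-\eta_r)|\le K_0+C\eps_1 .
\]
So Subsection \ref{flat} applies. Let $U^0$ and $W^0$ correspond to $\eta_0$; then $|U^0|\le C(K_0)$. By \eqref{Lq} and \eqref{morrey},
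\[
|U(X)-\langle U^0\rangle_{X,r}|\les\eps_1(1+\|U\|_{L^\infty}).
\]
For small $\eps_1$ this bounds $U$ by $C(K_0)+1$, and shows that $|U-U'|\les\eps_1$. The bounds on $\cB$ and on $W=-J(U)\cdot e_z/\mu^-|_{z=0}$ follow from \eqref{Lq}, Lemma \ref{tame} and the trace theorem.

Finally, test \eqref{weak} with a nonnegative bump $\varphi$ at scale $r$ around $(x,0)$ whose trace has integral $1$. This gives
\[
\Big|\int(W-W^0)\varphi|_{z=0}\Big|\les r^{-1/2}\|U-U^0\|_{L^q}\les\eps_1 .
\]
The oscillation of $W$ on the support of $\varphi$ is also $O(\eps_1)$. By \eqref{RT}, $\cT\ge1/K_0-C\eps_1$.
\end{proof}

\section{Proof of the main theorems}\label{sec5}

\subsection{Proof of Theorem \ref{th1}}
{\bf Step 1. Thresholding.} Let $(\psi_Q)$ be an inhomogeneous Meyer wavelet basis \cite{Mey}. We normalize it as $\psi_Q=\ell_Q\psi((x-x_Q)/\ell_Q)$, where $\ell_Q\le1$ and $\psi$ ranges over finitely many Schwartz functions. For $g=\sum\gamma_Q\psi_Q$,
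\[
\|g\|^2_{H^{s_c}}\approx\sum\gamma_Q^2,\qquad\Lambda(g)\les\sup|\gamma_Q|\ell_Q^{-d-1},\qquad\|g\|_{L^1}\les\sum|\gamma_Q|\ell_Q^{d+1}.
\]
In this proof we take $(\sum\gamma_Q^2)^{1/2}$ as the norm of $H^{s_c}$. Let $g_k$ be the sum of the terms with $|\gamma_Q|\ell_Q^{-d-1}\le2^k$. Then
\begin{equation}\label{thr}
\Lambda(g_k)\les2^k,\qquad\sum_{i\ge k}2^i\|g_{i+1}-g_i\|_{L^1}\les\|g-g_k\|^2_{H^{s_c}} .
\end{equation}

{\bf Step 2. A uniform time of existence.} Let $\eps_1$ be small compared with $\eps$ and with the gap of $\eta_0$. Let $\mathcal U$ be an open ball of radius $\eps_1$ which contains $\eta_0$ and is centered at a finite wavelet sum $\bar\eta$. Choose $K$ and $r_0$ so that the elements of $\mathcal U$ are $(\eps/4,r_0)$-flat, are bounded by $K/2$, and have gap at least $2r_0$. Fix $k_0\ge0$ with $2^{k_0}\ge\Lambda(\bar\eta)+\eps\ell_0^{-d-1}$.

Let $g$ be a finite wavelet sum with $\bar\eta+g\in\mathcal U$. For $k\ge k_0$, let $\eta^k$ be the smooth solution with datum $\bar\eta+g_k\in\mathcal U$. Only finitely many of these are distinct, and for large $k$ they equal the solution $\eta$ with datum $\bar\eta+g$.

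As long as they all lie in $\cC(K,r_0)$, Proposition \ref{mono} gives
\[
\Lambda(\eta^k(t))\les2^k,\qquad\|\eta^{k+1}(t)-\eta^k(t)\|_{L^1}\le\|g_{k+1}-g_k\|_{L^1}.
\]
By \eqref{thr}, Lemma \ref{interp} and the embedding $L^1\cap\dot H^{s_c}\subset L^2$,
\begin{equation}\label{tail}
\|\eta^{k'}(t)-\eta^k(t)\|_{H^{s_c}}\le C_d\|g-g_k\|_{H^{s_c}}\le C_d\eps_1,\qquad k'\ge k\ge k_0,
\end{equation}
where $C_d$ depends only on $d$. Lemma \ref{barrier}, Schauder estimates and the bound $|\phi|\le K$ control the slope, $1/a$ and $\cB$ in terms of $\Lambda$. So \eqref{Ek} gives, for $m\ge2$,
\begin{equation}\label{Em}
\frac d{dt}E_m^2+c(\Lambda)E^2_{m+1/2}\le C(\Lambda)E_m^2 ,
\end{equation}
and the solutions continue as long as they lie in $\cC$.

We show that they cannot leave $\cC$ before a time $T$ independent of $g$. By \eqref{tail}, applied with $k_0$ as the lower index,
\[
|\delta_h^2\eta^k|\le C(k_0)|h|^2+C_d'\eps_1|h|\le\tfrac\eps2|h|\qquad\text{for }|h|\le r_1,
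\]
where $r_1$ is independent of $g$. By Proposition \ref{mono}, $|\eta^k(t)-\eta^k(0)|\les t^{1/9}$. For small $T$ this gives the same flatness bound for $r_1\le|h|\le r_0$, and keeps the bounds on the height and the gap strict. A continuity argument proves the claim.

{\bf Step 3. Convergence.} Let $g$ run through a sequence of finite sums such that $\bar\eta+g$ converges in $\mathcal U$. By Proposition \ref{mono}, the solutions form a Cauchy sequence in $C([0,T];L^2)$.

The function $g-g_k$ contains only wavelets with $\ell_Q^{d+1}\le2^{-k}$. So by \eqref{tail}, $\eta-\eta^k$ is small in $C([0,T];H^{s_c})$ for large $k$, uniformly along the sequence. Fix such a $k$ and an integer $m\ge s_c+1$. Let $\eta^{k,j}$ be the solution obtained by keeping only the terms of $g_k$ with $\ell_Q\ge2^{-j}$. Let $c_j$ be the envelope \eqref{env} built from the wavelet blocks of $g$. By \eqref{Em} and Proposition \ref{mono},
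\[
\|\eta^{k,j}(t)\|_{H^m}\le C(k)c_j2^{j(m-s_c)},\qquad\|\eta^{k,j+1}(t)-\eta^{k,j}(t)\|_{L^2}\les c_j2^{-js_c}.
\]
By Lemma \ref{sum}, $\eta^k-\eta^{k,j}$ is uniformly small in $C([0,T];H^{s_c})$ for large $j$.

Thus the solutions lie arbitrarily close to a bounded subset of $C([0,T];H^m)$. Hence they converge in $C([0,T];H^{s_c})$, and the solution map extends continuously to $\mathcal U$. For $t\ge t_0>0$, Proposition \ref{mono} bounds $\Lambda$ uniformly. Then \eqref{Em} and $E_{m+1/2}^2\gtrsim E_m^{2+1/m}$ bound every $E_m$ for $t\ge2t_0$. So the limit is a smooth solution on $(0,T]$.

{\bf Step 4. Uniqueness and global existence.} Two solutions as in the theorem have compact range in $H^{s_c}$, so they take values in a common set $\cC$. Letting $t_0\to0$ in Proposition \ref{mono}$(ii)$ gives uniqueness.

If $\Gamma^-=\emptyset$, then data in $H^s$ with $s>s_c$ have global solutions in $C([0,\infty);H^s)$ by \cite[Theorem 2.1]{AK}. We apply this to $\eta(T)$. Continuous dependence on any bounded time interval follows by covering the orbit with finitely many neighborhoods $\mathcal U$. \qed

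\subsection{Proof of Theorem \ref{th2}}\label{proof2}
Fix an integer $k\ge s_c+2$. Consider a smooth solution satisfying the conclusions of Lemma \ref{stable}. By interpolation, $\cB E_{k-1/2}\les E_{s_c}E_k$. So \eqref{Ek} becomes
\[
\frac d{dt}E_k^2+cE_{k+1/2}^2\les E^2_{s_c+1/2}E_k^2,\qquad\text{where }E^2_{k+1/2}\gtrsim E_k^{2+1/(k-s_c)}.
\]
If $E_{s_c+1/2}$ is bounded in $L^2(0,T)$, we deduce
\begin{equation}\label{smooth}
\|\eta\|_{Z^k}\les E_k(0),\qquad E_k(t)\les\big(t+E_k(0)^{-1/(k-s_c)}\big)^{-(k-s_c)}.
\end{equation}

{\bf Existence.} Let $\eta_0\in\mathcal K$, and let $c_j$ be its envelope \eqref{env}. Let $\eta^j$ be the solution whose datum is the smooth truncation of $\eta_0$ at frequency $2^j$. Choose $j_0$ so that $\epsilon^2=\sum_{j\ge j_0}c_j^2$ is small, uniformly on $\mathcal K$. For $j\ge j_0$ we have $\mathrm d_{2^{-j}}(\eta^j(0))\les\epsilon$. So Lemma \ref{stable} applies to these data, and $\eta^j$ exists for a short time.

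Fix $J$, and assume that on $[0,T]$, for $j_0\le j\le J$,
\begin{equation}\label{boot}
\mathrm d_{t+2^{-j}}(\eta^j(t))\le\eps_1/2,\qquad\|E_{s_c+1/2}(\eta^j)\|_{L^2(0,T)}\le1 .
\end{equation}
Lemma \ref{stable} then applies to $\eta^j(t)$ and $\eta^{j+1}(t)$ with the same $r=t+2^{-j}$. By \eqref{smooth} and \eqref{D},
\begin{equation}\label{envb}
\|\eta^j\|_{Z^k}\les c_j2^{j(k-s_c)},\qquad\|\eta^{j+1}-\eta^j\|_{Z^0}\les c_j2^{-js_c},\qquad E_k(\eta^j(t))\les r^{-(k-s_c)}.
\end{equation}
Lemma \ref{sum} gives $\|\eta^j-\eta^{j_0}\|_{Z^{s_c}}\les\epsilon$.

The function $\eta^{j_0}$ is bounded in $H^k$, and its time derivative in $H^{1/2}$, by constants depending on $j_0$. So if $T\le2^{-j_0}$ is small, depending on $j_0$, then $\|\eta^{j_0}(t)-\eta^{j_0}(0)\|_{H^{s_c+1/2}}\le\epsilon$. Consequently
\[
\|\eta^j(t)-\eta_0\|_{H^{s_c}}+\|E_{s_c+1/2}(\eta^j)\|_{L^2(0,T)}\les\epsilon .
\]
Integrating $\|\p_t\eta^j\|_Y\les E_{s_c+1/2}$, we get
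\[
\|\eta^j(t)-\eta_0\|_Y\les c_j2^{-j/2}+\epsilon t^{1/2}\les\epsilon r^{1/2}.
\]
Interpolating $\eta^j-\eta^{j_0}$ between $H^{s_c}$ and $H^k$ gives $r^{1/2}E_{s_c+1/2}(\eta^j(t))\les\epsilon^{1/2}$.

For small $\epsilon$ these bounds strictly improve \eqref{boot}. By continuity and Remark \ref{cont}, \eqref{boot} holds on an interval $[0,T]$ independent of $J$ and of $\eta_0\in\mathcal K$. By \eqref{envb} and Lemma \ref{sum}, $\eta^j$ converges in $Z^{s_c}(T)$, uniformly on $\mathcal K$. Since \eqref{smooth} holds for all large $k$, the limit is a smooth solution on $(0,T]$ with values in $\cA(K)$.

{\bf Continuous dependence.} Let $\eta_{0,i}\to\eta_0$ in $\mathcal K$, and fix $j$. For large $i$, the approximations $\eta_i^j$ satisfy $\mathrm d_{t+2^{-j}}(\eta_i^j(t))\le\eps_1$ relative to $\eta_0$. So \eqref{D} gives $\eta^j_i\to\eta^j$ in $Z^0$, and hence in $Z^{s_c}$ by \eqref{envb}. The uniform convergence in $j$ concludes the argument.

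{\bf Uniqueness.} Let $\eta$ be any solution in the stated class. For small $t$, \eqref{Lq} gives $\cB+\|\p_t\eta\|_Y\les E_{s_c+1/2}$. Hence $t^{-1/2}\|\eta(t)-\eta_0\|_Y\to0$, and $E_k(t)\les t^{-(k-s_c)}$ by \eqref{smooth}. Since $\eta(t)\to\eta_0$ in $H^{s_c}$, interpolation gives $t^{1/2}E_{s_c+1/2}\to0$. Thus $\mathrm d_t(\eta(t))\to0$.

By Lemma \ref{stable}, \eqref{D} therefore applies to any two such solutions for small $t$, with $\cB\in L^2_t$. So they agree for small $t$. They agree afterwards by the uniqueness of smooth solutions. \qed

\begin{proof}[Proof of Remark \ref{besov}]
If $\eta_0\in B^{s_c}_{2,1}$, then $\eta_0$ is Lipschitz and $\sum c_j<\infty$. Let $U^j$ correspond to $\eta^j(0)$. For large $j$, \eqref{Lq} and \eqref{morrey} with $r=2^{-j}$ give
\[
\|U^{j+1}-U^j\|_{L^\infty}\les c_j(1+\|U^j\|_{L^\infty}+\|U^{j+1}\|_{L^\infty}).
\]
So $U^j$ converges uniformly, and its limit is $U^0$ by Lemma \ref{tame}. Finally, \eqref{envb} gives $\|\eta^{j+1}(t)-\eta^j(t)\|_{B^{s_c}_{2,1}}\les c_j$.
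\end{proof}

\subsection{Proof of Theorem \ref{th3}}
Reflection in $y$ exchanges the viscosities. Multiplying $\jr$, or both viscosities, by a constant only rescales time. These operations preserve $\cT/\jr$. We may therefore assume
\[
\mu^\pm=1\mp\sA,\qquad0<\sA<1,\qquad\jr=\kappa\jm,
\]
with $\kappa>0$ at our disposal. By scaling, it is enough to obtain a small $\dot H^{s_c}$ norm and a finite lifespan.

All interfaces below have small slope, and we straighten them on the whole space by $\varrho=z+\sE\eta$, now with $\sE=e^{z^2\Delta}$. Norms are taken on the two half-spaces. The proof of Lemma \ref{tame} then needs no cutoff, and gives $\|\na^kU\|_{L^2}\les\|\eta\|_{\dot H^{k+1/2}}$ for bounded $U$. If $\cnx(\mu^{-1}A\na g)=\cnx F$ and $\na g\in L^2$, then
\begin{equation}\label{glob}
\|\na g\|_{W^{m,p}}\les\|F\|_{W^{m,p}},\qquad p\in\{2,q\},
\end{equation}
with a constant which is polynomial in $\|A\|_{C^m}$. For $m=0$ this follows by perturbation from the case $A=I$ in Appendix \ref{appA}. For $m\ge1$ one differentiates the equation.

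{\bf Step 1. Interfaces in a uniform flow.} For a \emph{state} $\bs=(\tau,\omega)\in\R^2$ and an interface $f$, let
\[
\pi^\pm_{f,\bs}=\tau x_1-\mu^\pm\omega y+\psi^\pm,\qquad\na\psi^\pm\in L^2,
\]
be the continuous solution of $\cnx(\mu^{-1}\na\pi)=0$. Put $w[f,\bs]=-\mu^{-1}N\cdot\na\pi|_\Sigma$, which is linear in $\bs$. The Muskat problem corresponds to $\bs=(0,\kappa)$ and $\psi^\pm=\phi^\pm$. In that case we write $\pi_\eta$ and $w_\eta$, and
\[
w_\eta=W(\eta)+\kappa=\cT/\jm .
\]

The traces of $\psi^\pm$ satisfy
\[
\mu^\pm(w-\omega)=\tau\p_1f\pm G(\mp f)\psi^\pm,\qquad\psi^--\psi^+=2\sA\omega f .
\]
By \eqref{glob} and a Neumann series, $w-\omega$ and the gradients of these traces are analytic functions of small $f\in H^m$, with values in $H^{m-1}$, for large $m$. Recall from \cite{CrS} that $G(f)=|D|+G_1(f)+\cdots$, where $G_1(f)g=-\cnx(f\na g)-|D|(f|D|g)$. Solving order by order, we find
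\begin{align}
w&=\omega+\tau\p_1f-\sA\omega|D|f+\sA\tau G_1(f)|D|^{-1}\p_1f-\sA^2\omega G_1(f)f+O(f^3),\label{wexp}\\
\psi^\pm&=-\sA\tau|D|^{-1}\p_1f\mp\sA\mu^\pm\omega f+O(f^2).\label{psiexp}
\end{align}
When $\tau=0$, the quadratic term of $\psi^\pm$ is
\begin{equation}\label{seed}
-\mu^+\mu^-\sA\omega\big(\tfrac12|D|f^2-f|D|f\big).
\end{equation}
We write $\dot w[f,\bs]$ for the derivative of $w[\cdot,\bs]$ at $f$ in the direction $w[f,\bs]-\omega$. It tends to $0$ at infinity. Along a solution of the Muskat problem, $\p_tw_\eta=\dot w_\eta$.

{\bf Step 2. A profile that loses the sign.} Put
\[
\Theta(F)=\p_1\big(G_1(F)|D|^{-1}\p_1F-|D|F\big)(0).
\]
We claim that there is $F\in C_c^\infty$ with $\Theta(F)<0$ and $\p_1F\ge-1$, with equality exactly at the origin. Start from $H\in C_c^\infty$ with the second property. Write $x=(x_1,x')$, and take $F=H+g(x')\chi(x_1/L)$ with $g\in C_c^\infty(\R^{d-1}\setminus\{0\})$. For large $L$ the second property is kept. As $L\to\infty$, the $x_1$-derivative of the added term tends to $0$ in every $H^m$. Hence
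\[
\Theta(F)\to\Theta(H)-|D|(g\,\p_1^2H)(0)=\Theta(H)+c_d\int g(x')H(x)\,\p_1^2|x|^{-d-1}dx .
\]
After adding to $H$ a small bump near a distant point of the $x_2$-axis, the last integral is a nonzero linear form in $g$. A suitable $g$ proves the claim.

Let $f_*=\delta F$ with $\delta$ small. Then $w[f_*,(0,1)]$ lies between $1/2$ and $3/2$. So by \eqref{wexp} there is $\omega_*=\delta+O(\delta^2)$ such that $w_*=w[f_*,(1,\omega_*)]$ has minimum $0$. We have $w_*-\omega_*=\delta\p_1F+O(\delta^2)$, so the zeros of $w_*$ tend to the origin as $\delta\to0$. At a zero, $\p_1w_*=0$, and \eqref{wexp} gives
\[
\dot w_*:=\dot w[f_*,(1,\omega_*)]=\sA\delta^2(\Theta(F)+o(1))<0 .
\]
Fix such a $\delta$, so small that $\|f_*\|_{H^{s_c}}+\|\na f_*\|_{L^\infty}\le\eps/4$. There are $c_1>0$ and a neighborhood $\mathcal O$ of the zero set of $w_*$ on which $\dot w_*\le-2c_1$.

{\bf Step 3. Inserting a bump at a small scale.} Let $\eta\in C_c^\infty$ be even in $x'$ and vanish near $0$. Then $\na\pi_\eta(0)=\na\pi_{0,\bs}$ on both sides, for some $\bs$ which we call the state of $\eta$. Let $b=\lambda^{-1}\eta(\lambda\,\cdot)$ and $f\in C^\infty_c$. We claim that in straightened variables, as $\lambda\to0$,
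\begin{equation}\label{glue}
\na\pi_{b+f}-\na\pi_b-\na(\pi_{f,\bs}-\pi_{0,\bs})\to0\quad\text{in every }H^m,\qquad\dot w_{b+f}\to\dot w[f,\bs]\quad\text{uniformly}.
\end{equation}
Indeed, the first expression is $\na g$, where $g$ is as in \eqref{glob} with
\[
-\mu F=(A_{b+f}-A_b)\na\pi_b-(A_f-I)\na\pi_{0,\bs}+(A_{b+f}-A_f)\na(\pi_{f,\bs}-\pi_{0,\bs}).
\]
We have $\na\sE b\to0$ and $\na\pi_b\to\na\pi_{0,\bs}$, boundedly and pointwise, with all derivatives. The functions $\na\sE f$ and $\na(\pi_{f,\bs}-\pi_{0,\bs})$ belong to $H^\infty$. So $F\to0$ in $H^m$ by dominated convergence, which proves the first limit.

Since $\|\na\sE w_b\|_{W^{m,q}}=O(\lambda^{1/2})$, it follows that $\na\sE w_{b+f}\to\na\sE w[f,\bs]$ in $W^{m,q}$. The variation $\dot\pi$ solves
\begin{equation}\label{dotpi}
\cnx(\mu^{-1}A\na\dot\pi)=-\cnx(\mu^{-1}A'[\na\sE w]\na\pi).
\end{equation}
By \eqref{glob} with $p=q$ and dominated convergence, $\na\dot\pi$ converges in $W^{m,q}$. This gives the second limit.

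The last term in the first limit of \eqref{glue} decays at infinity, while $\na\pi_b\to\na\pi_{0,\bs}$ locally. So at each point $\na\pi_{b+f}$ is within $o(1)$ of either $\na\pi_b$ or $\na\pi_{f,\bs}$. Likewise, $w_{b+f}$ is within $o(1)$ of either $w_b$ or $w[f,\bs]$. The supports of $b$ and $f$ are eventually disjoint, and $\|b+f\|^2_{\dot H^{s_c}}\to\|\eta\|_{\dot H^{s_c}}^2+\|f\|^2_{\dot H^{s_c}}$.

{\bf Step 4. Creating the flow.} We construct $\eta$ as in Step 3 with arbitrarily small slope and $\dot H^{s_c}$ norm, with state arbitrarily close to $(1,\omega_*+2\kappa)$, and with
\[
w_\eta\ge0.9\kappa,\qquad|\na\pi_\eta|\le C,
\]
where $C$ is independent of $\kappa$.

Start from a very small radial bump. By \eqref{psiexp} and \eqref{seed}, $\p_1\pi\ne0$ at some point of the $x_1$-axis outside its support. After a translation and a reflection, the state is $(\tau_0,\omega_0)$, with $0<\tau_0<1$ and $\omega_0$ as close to $\kappa$ as we wish.

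On functions which are even in $x'$ and supported away from $0$, the forms $\p_1^2|D|^{-1}f(0)$ and $|D|f(0)$ have kernels proportional to $\p_1^2|x|^{1-d}$ and $|x|^{-d-1}$. They are linearly independent because $d\ge2$. Choose such an $f\in C_c^\infty$ with
\[
-\sA\p_1^2|D|^{-1}f(0)=\beta_1:=\log\frac1{\tau_0},\qquad-\sA|D|f(0)=\beta_2:=\log\frac{\omega_*+2\kappa}{\omega_0}.
\]
Now apply Step 3 $j$ times in succession with the bump $f/j$, taking each $\lambda$ so small that the $o(1)$ errors are at most $j^{-2}$. By \eqref{wexp} and \eqref{psiexp}, each insertion changes the state by
\[
(\tau,\omega)\mapsto\big((1+\beta_1/j)\tau,(1+\beta_2/j)\omega\big)+O(j^{-2}).
\]
After $i$ insertions the state is $(\tau_0e^{i\beta_1/j},\omega_0e^{i\beta_2/j})+O(1/j)$. At each point, $w$ and $\na\pi$ are within $O(1/j)$ of their values for the first bump or for one of these states. The added slope is $O(1/j)$, and the added $\dot H^{s_c}$ norm is $O(j^{-1/2})$. A large $j$ gives the required $\eta$.

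Finally, insert $f_*$ with $\lambda$ very small, and call the result $\eta_0$. Its slope and $\dot H^{s_c}$ norm have sum at most $\eps/2$. By linearity in $\bs$, the minimum of $w[f_*,(1,\omega_*+2\kappa)]$ is at least $\kappa$, and its value at the zeros of $w_*$ is at most $3\kappa$. We can therefore arrange that
\begin{equation}\label{data}
w_{\eta_0}\ge0.8\kappa,\qquad\inf_{\mathcal O}w_{\eta_0}\le4\kappa .
\end{equation}
We can also arrange that, as $\kappa\to0$, $w_{\eta_0}\to w_*$ locally uniformly and $\dot w_{\eta_0}\to\dot w_*$ uniformly. Moreover, $\|U\|_{L^\infty}$, $\|\na U\|_{W^{m,q}}$ and $\|\eta_0\|_{\dot H^m}$ stay bounded for each $m>s_c$, because the contribution of $b$ to the last two norms vanishes as $\lambda\to0$. By \eqref{data}, $\cT|_{t=0}\ge\jr/2$.

{\bf Step 5. The evolution.} Constants are now independent of $\kappa$. Let $T^*$ be the lifespan of the smooth solution with datum $\eta_0$. Let $T\le\min(T^*,8\kappa/c_1)$ be maximal such that
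\begin{equation}\label{boot3}
\|U(t)-U(0)\|_{W^{3,q}}\le c_0\qquad\text{on }[0,T),
\end{equation}
where $c_0$ is a small constant which keeps the slope small. Since $w=w_\eta$ is the trace of a smooth function of $U$, \eqref{glob} and \eqref{dotpi} give
\begin{equation}\label{dtU}
\|\p_tU\|_{W^{m,q}}\les(1+\|\na U\|_{W^{m,q}})^{C},\qquad m\le3 .
\end{equation}
In particular $\p_tU$ is bounded in $W^{2,q}$. Differentiating \eqref{dotpi} once more shows that $\p_t^2U$ is bounded in $W^{1,q}$, so $|\p_t^2w|\les1$. Thus $\p_tw=\dot w_*+o(1)$ uniformly on $[0,T)$, as $\kappa\to0$.

On $\mathcal O$ we have $\p_tw\le-c_1$ and $w>0$. Hence $w\ge c_1(T-t)$ there, and $T\le4\kappa/c_1$ by \eqref{data}. Outside $\mathcal O$ we have $w\ge\kappa/2$: for large $|x|$ this follows from \eqref{data} and $|\dot w_*|\le c_1/50$, and on the remaining compact set $w_*$ is bounded below. Therefore
\begin{equation}\label{low}
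\underline a(t)\gtrsim T-t .
\end{equation}

Apply Lemma \ref{garding} with $\ell=1$, $\gamma'=1/2$ and $\zeta=\p_x^k\eta$. The Moser commutator estimate gives
\[
\|R\|_{L^2}\le C_k\|\na U\|_{L^\infty}\|\na^{k-1}U\|_{L^2}\le C_k\|\eta\|_{\dot H^{k-1/2}}.
\]
The variational estimate gives $\|\dot U\|_{L^2}\le C(\|\zeta\|_{\dot H^{1/2}}+\|R\|_{L^2})$, with $C$ independent of $k$. By Young's inequality and interpolation,
\[
\frac d{dt}\|\eta\|^2_{\dot H^k}\le\frac{C}{\underline a}\,\mathcal E,\qquad\mathcal E:=\|\eta\|^2_{\dot H^k}+C_k'\|\eta\|^2_{\dot H^{k-1}},
\]
again with $C$ independent of $k$. Also
\[
\frac d{dt}\|\eta\|^2_{\dot H^{k-1}}\le2\|\eta\|_{\dot H^{k-1/2}}\|W\|_{\dot H^{k-3/2}}\le C_k\mathcal E .
\]
By \eqref{low} and Gr\"onwall's lemma,
\[
\mathcal E(t)\le C_k\Big(\frac T{T-t}\Big)^{C_2},\qquad C_2\text{ independent of }k .
\]

The Gagliardo--Nirenberg inequality gives $\|\na^4U\|_{L^q}\les\|\na U\|_{L^q}^{1-\theta}\|\na^{k-1}U\|_{L^2}^\theta$, with $\theta=3/(k-2-d/2)$. Fixing $k$ large, we deduce from \eqref{dtU} that
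\[
\|\p_tU\|_{W^{3,q}}\les\Big(\frac T{T-t}\Big)^{1/2},\qquad\text{hence}\qquad\|U(t)-U(0)\|_{W^{3,q}}\les T\les\kappa .
\]
For small $\kappa$ this strictly improves \eqref{boot3}. So $T^*=T\le4\kappa/c_1$, and the slope and $\cB$ stay bounded on $[0,T^*)$. By Remark \ref{cont}, $\inf_x\cT$ cannot stay bounded away from $0$. It is Lipschitz in time, so it tends to $0$ as $t\to T^*$. \qed

\appendix
\section{Elliptic estimates and paradifferential calculus}\label{appA}

Let $\Omega$ be the region below a graph of slope at most $1$, with $0\in\p\Omega$. Let $u>0$ and $v$ be harmonic in $\Omega\cap B_1$ and vanish on $\p\Omega\cap B_1$, with $u(-e_y/2)=1$. The boundary Harnack principle \cite{CS} states that if $v>0$, then $v/u$ is comparable to $v(-e_y/2)$ in $\Omega\cap B_{1/2}$, and its $C^\gamma$ norm there is at most $Cv(-e_y/2)$. The constants $C$ and $\gamma$ depend only on $d$.

If the graph is bounded in $C^{k+\alpha}$, with $k\ge1$ and $0<\alpha<1$, then without a sign condition on $v$ we have \cite[Theorem 1.1]{DS}
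\begin{equation}\label{DS}
\|v/u\|_{C^{k+\alpha}(\Omega\cap B_{1/2})}\les\|v\|_{L^\infty(\Omega\cap B_1)} .
\end{equation}
If the graph is bounded in $C^2$, the local form of the intermediate Schauder estimate \cite{GH} reads, with the weighted norms of Section \ref{sec3},
\begin{equation}\label{GH}
\|w\|_{C^{5/4}}+|\na^2w|_{-3/4}\les\|w\|_{L^\infty}+\|w\|_{C^{5/4}(\p\Omega)}+|\Delta w|_{-3/4}.
\end{equation}
The left side is taken in $B_{1/2}$ and the right side in $B_1$.

Let $2\le q<\infty$. Let $\mathsf M(x,z)$ be a bounded, uniformly elliptic matrix which is measurable in $z$, and whose mean oscillation in $x$ is sufficiently small on all cubes below a fixed size. Dong and Kim \cite[Theorem 2.2]{DK} prove that $\cnx(\mathsf M\na\,\cdot)-\lambda$ is an isomorphism from $W^{1,q}$ to $W^{-1,q}$ for large $\lambda$. By the usual localization, $H^1$ solutions of $\cnx(\mathsf M\na w)=\cnx F$ satisfy
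\begin{equation}\label{DK}
\|\na w\|_{L^q(B_r)}\le C_r\big(\|F\|_{L^q(B_{2r})}+\|\na w\|_{L^2(B_{2r})}\big).
\end{equation}
If $\mathsf M$ depends only on $z$, the same theorem gives $\|\na w\|_{L^q}\les\|F\|_{L^q}$ on the whole space.

We use the paradifferential operators $T_\sigma$ of \cite[Appendix C]{NP}, which include a cutoff of the low frequencies. The class $\Gamma^m_\gamma$, $0<\gamma<1$, consists of symbols of order $m$ that are $C^\gamma$ in $x$. Let $\sigma\in\Gamma_\gamma^m$ and $\sigma'\in\Gamma^{m'}_\gamma$. The operators
\[
T_\sigma,\qquad T_\sigma T_{\sigma'}-T_{\sigma\sigma'},\qquad T_\sigma^*-T_{\bar\sigma},\qquad T_{\na_x\sigma}
\]
have orders $m$, $m+m'-\gamma$, $m-\gamma$ and $m+1-\gamma$ respectively, with norms controlled by the seminorms of the symbols. For a function $f\in C^\gamma$ and $0<\gamma'<\gamma$, Bony's decomposition gives $\|(f-T_f)g\|_{L^2}\les\|f\|_{C^\gamma}\|g\|_{H^{-\gamma'}}$.

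\section{Two summation lemmas}\label{appB}

The first lemma rests on a weak-type bound of the kind used in \cite{CDDD,BSVY}.

\begin{lemm}\label{interp}
If $f=\sum f_k$ is a finite sum with $\Lambda(f_k)\le2^k$, then $\|f\|^2_{\dot H^{s_c}}\les\sum2^k\|f_k\|_{L^1}$.
\end{lemm}

\begin{proof}
Put $\mathsf Dg(x,h)=|h|^{-d-2}|\delta^n_hg(x)|$ and $d\mathfrak m=|h|^2dx\,dh$. By Plancherel's theorem, $\int(\mathsf Df)^2d\mathfrak m=c\|f\|^2_{\dot H^{s_c}}$. If $\mathsf Dg(x,h)>\lambda$, then $|h|^{d+2}<2^n|g(x+ih)|/\lambda$ for some $0\le i\le n$. Changing variables in $x$ and integrating first in $h$, we get $\mathfrak m\{\mathsf Dg>\lambda\}\les\|g\|_{L^1}/\lambda$. Since $\mathsf D\sum_{i\le k}f_i\le2^{k+1}$, it follows that
\[
\mathfrak m\{\mathsf Df>2^{k+2}\}\les2^{-k}\sum_{i>k}\|f_i\|_{L^1}.
\]
Multiply by $4^k$ and sum over $k\in\mathbb Z$.
\end{proof}

The second lemma is the frequency envelope form of the Bona--Smith argument; see \cite{IT}. If $P_ig$, $i\ge0$, are the Littlewood--Paley or wavelet blocks of $g$, its envelope is
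\begin{equation}\label{env}
c_j=2^{-j/4}+\sum_i2^{-|i-j|/4}\|P_ig\|_{H^{s_c}} .
\end{equation}
Then $\sum_{j\ge J}c_j^2\to0$ as $J\to\infty$, uniformly on compact subsets of $H^{s_c}$.

\begin{lemm}\label{sum}
Let $m>s_c$, and let $X^s$ denote either $Z^s(T)$ or $C([0,T];H^s)$. If $\|f_j\|_{X^0}\le c_j2^{-js_c}$ and $\|f_j\|_{X^m}\le c_j2^{j(m-s_c)}$, then $\|\sum_{j\ge J}f_j\|^2_{X^{s_c}}\les\sum_{j\ge J}c_j^2$.
\end{lemm}

\begin{proof}
The Littlewood--Paley blocks satisfy $\|P_if_j\|_{X^{s_c}}\les c_j2^{-\beta|i-j|}$, with $\beta=\min(s_c,m-s_c)$. Apply Young's inequality for sequences.
\end{proof}

\end{document}
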